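\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Vol}{\mathcal V}
\newcommand{\dbar}{\bar\partial}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\nrm}[1]{[\![#1]\!]}

\begin{document}

\title{Polynomial Cells, Saturated Domains and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We call a pseudoconvex domain saturated at a boundary point of finite type if, near that point, the Bergman kernel on the diagonal is comparable to the inverse volume of an inscribed polynomial ball. We show that this one inequality implies a structure of homogeneous space, the existence of adapted plurisubharmonic functions, and sharp estimates for the Bergman kernel, the invariant metrics and the Bergman and Szeg\H o projections. Charpentier and Dupain proved such estimates for completely geometrically separated domains, which form a strictly smaller class. We also obtain a necessary and sufficient condition for a geometrically separated domain to be completely so. Finally, we give a real-analytic pseudoconvex domain in $\C^3$ whose Bergman and Szeg\H o projections are bounded on $L^p$ only for $p=2$, so finite type alone does not suffice.
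\end{abstract}

\maketitle

\section{Introduction}

On a smoothly bounded pseudoconvex domain of finite type, the $L^2$ theory of the Bergman and Szeg\H o projections rests on Catlin's subelliptic estimate \cite{Ca87}. Sharp pointwise, $L^p$ and H\"older estimates require more, namely a description of the boundary at every point and every scale. Such a description was found in $\C^2$ \cite{Ca89,NRSW}, for convex domains \cite{Mc94,McS94,McS97}, for Levi forms with comparable eigenvalues \cite{Koe}, and for locally diagonalizable Levi forms \cite{FKM,CD06}.

Charpentier and Dupain \cite{CD} brought the higher-dimensional cases into one theory. Their main estimates (Theorems 6.1--6.3 there) concern \emph{completely geometrically separated} domains. This hypothesis has two parts. Extremal bases must exist at all points and scales, inside one fixed $(n-1)$-dimensional space of vector fields. In addition, there must be bounded plurisubharmonic functions adapted to these bases. Their general construction of such functions needs a further condition, strong extremality, which is also the hypothesis of their local theorem on the Szeg\H o projection.

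Zimmer \cite{Zi} later studied invariant metrics and the $\dbar$-Neumann operator on domains of bounded intrinsic geometry; there too a plurisubharmonic potential is part of the hypothesis. Khanh and Raich \cite{KR} state $L^p$ estimates for all $h$-extendible domains, but we shall see that these cannot hold in that generality.

\medskip

In this paper we assume neither extremal bases nor plurisubharmonic functions. If $\Phi$ is a polynomial automorphism of $\C^n$ which maps the unit ball $B_1$ into $\Omega$ and $0$ to $z$, the mean value inequality gives
\[
K_\Omega(z,z)\le 1/\mathrm{Vol}(\Phi(B_1)).
\]
Our only hypothesis, besides finite type, is that for each $z$ this is sharp up to a uniform constant for some $\Phi$ of bounded degree. We then call $\Omega$ \emph{saturated}. The main result (Theorems \ref{thm:kernel} and \ref{thm:proj}) is that the sharp estimates for the kernel, the metrics and the two projections all hold on saturated domains, locally and globally.

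Saturation follows from the diagonal estimate of \cite[Theorem 6.1]{CD}, so that one conclusion implies the others. It also holds for all smooth cyclic covers $\{(z_1^m,z_2,\dots,z_n)\in G\}$ of convex domains $G\ni0$ of finite type, and some of these are not completely geometrically separated. Within the theory of \cite{CD}, we replace strong extremality by a condition which is necessary and sufficient (Theorem \ref{thm:cgs}).

Some hypothesis beyond finite type is needed. Theorem \ref{thm:counter} gives real-analytic pseudoconvex domains, one of them $h$-extendible, on which both projections are unbounded on $L^p$ for every $p\ne2$. This answers negatively a question in \cite{Ze}, which asks whether the Bergman projection of a smooth bounded pseudoconvex domain is always bounded for $p$ near $2$. Du \cite{Du} has recently shown that sup-norm estimates for $\dbar$ can also fail on domains of finite type.

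The new step is in Section \ref{sec:cells}. There we follow the $L^2$ mass of normalized Bergman kernels to prove that the scaling limits of a saturated domain have no analytic discs in their boundaries. The later sections adapt methods of Catlin \cite{Ca84,Ca87,Ca89}, Kerzman \cite{Ke}, Bell \cite{Be81}, Nagel, Rosay, Stein and Wainger \cite{NRSW}, and McNeal and Stein \cite{Mc94,McS94,McS97}.

\section{Notations and organization of the paper}

Throughout, $\Omega=\{\rho<0\}\subset\C^n$, $n\ge2$, is bounded and pseudoconvex with $C^\infty$ boundary. By \cite{DF77} we may choose $\rho\in C^\infty(\C^n)$, constant outside a compact set, and $\eta\in(0,1)$ so that $-(-\rho)^\eta$ is plurisubharmonic in $\Omega$. We write $\delta(z)$ for the distance to $\partial\Omega$, $\pi(z)$ for the nearest boundary point, and $\nu(p)$ for the outer unit normal at $p\in\partial\Omega$.

The Bergman kernel of a domain $D$ is $K_D$, and $K=K_\Omega$. The normalized kernel is $k_z=K_D(\cdot,z)K_D(z,z)^{-1/2}$. The Bergman and Szeg\H o projections of $\Omega$ are $P_B$ and $P_S$. We write $B_r=\{|x|<r\}\subset\C^n$, $|E|$ for Lebesgue measure, and $\sigma$ for surface measure. The notation $\Hess f\ge c$ means that the complex Hessian of $f$ is at least $c$ times the identity.

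For a polynomial map $\theta$ put $\|\theta\|=\sup_{B_1}|\theta|$. In bounded degree this norm controls all coefficients. We use the Remez inequality \cite{BG}: a polynomial of degree at most $d$ which is bounded by $1$ on a subset of $B_A$ of measure at least $1/A$ has coefficients at most $C(A,d,n)$.

Let $\A_d$ be the set of polynomial automorphisms $\Phi$ of $\C^n$ such that $\Phi$ and $\Phi^{-1}$ have degree at most $d$. The Jacobian determinant $J\Phi$ is constant. A family in $\A_d$ is called \emph{bounded} if $\|\Phi\|+\|\Phi^{-1}\|$ is bounded on it; it is then relatively compact in $\A_d$. We put $\Omega_\Phi=\Phi^{-1}(\Omega)$, so that
\[
K_{\Omega_\Phi}(x,y)=|J\Phi|^2K(\Phi(x),\Phi(y)).
\]

Implicit constants may depend on parameters such as a radius $A$ or an order of derivation, but never on the point or the scale. Statements are made for scales below a threshold depending on the same parameters. Neighborhoods $W\Subset V\Subset V_0$ of a boundary point $p_0$ are shrunk finitely many times without mention.

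\medskip

Section \ref{sec:cells} introduces cells and studies their scaling limits. Section \ref{sec:hom} builds the pseudo-distance, and Section \ref{sec:psh} the plurisubharmonic functions. The analytic estimates are in Section \ref{sec:app} and the examples in Section \ref{sec:ex}.

\section{Cells and limit models}\label{sec:cells}

\subsection{Definition}

\begin{definition}
A \emph{$(d,c)$-cell} of a domain $D$ at $z$ is a map $\Phi\in\A_d$ such that
\[
\Phi(0)=z,\qquad \Phi(B_1)\subset D,\qquad K_D(z,z)|J\Phi|^2\ge c.
\]
We say that $\Omega$ is \emph{saturated} at $p_0\in\partial\Omega$ if $p_0$ is of finite $1$-type and there are $d$, $c>0$ and a neighborhood $V_0$ of $p_0$ such that $\Omega$ has a $(d,c)$-cell at every point of $V_0\cap\Omega$.
\end{definition}

Until the end of Section \ref{ssec:psh} we assume that $\Omega$ is saturated at $p_0$. By \cite{DA} we may suppose that all points of $V_0\cap\partial\Omega$ are of finite type.

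\subsection{Basic properties of cells}

Let $\Phi$ be a $(d,c)$-cell of $D$ at $z$, and put $Q=\Phi(B_{1/2})$ and $c_0=c|B_{1/2}|$. The mean value inequality gives
\begin{equation}\label{eq:mass}
\int_Q|k_z|^2\ge c_0,\qquad \sup_Q|g|\lesssim|J\Phi|^{-1}\|g\|_{L^2(D)}\quad\text{for holomorphic }g.
\end{equation}

\begin{lemma}\label{lem:remez}
The maps $\Theta\in\A_d$ which satisfy $|J\Theta|\ge1/A$ and send a subset of $B_A$ of measure at least $1/A$ into $B_A$ form a bounded family.
\end{lemma}

\begin{proof}
Apply the Remez inequality to $\Theta$ on that subset, and to $\Theta^{-1}$ on its image.
\end{proof}

\begin{lemma}\label{lem:scale}
There is $\varepsilon_0>0$ such that, if $\Phi$ is a cell at $z\in V\cap\Omega$ and $\delta=\delta(z)$ is small, then:
\begin{enumerate}
\item $\|\Phi-z\|\lesssim\delta^{\varepsilon_0}$;
\item $R_\Phi=\delta^{-1}\rho\circ\Phi$ is a real polynomial of bounded degree with bounded coefficients, up to an error which is $O(\delta)$ in $C^k(B_A)$ for all $k$ and $A$;
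\item the polynomial map $G_\Phi(x,e)=\Phi^{-1}(\Phi(x)+\delta e)$, $(x,e)\in\C^n\times\C^n$, has bounded coefficients.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Omega$ is bounded, a sequence of cells whose centers tend to $p\in\overline V\cap\partial\Omega$ has a limit point $\Phi_\infty$. The plurisubharmonic function $-(-\rho\circ\Phi_\infty)^\eta$ on $B_1$ has its maximum $0$ at the origin. So $\Phi_\infty(B_1)\subset\partial\Omega$, and $\Phi_\infty$ is constant by finite type. Hence $\Phi(B_1)\subset V_0$ for small $\delta$.

The function $|\rho\circ\Phi|^\eta$ is superharmonic, so its mean on $B_{1/2}$ is $O(\delta^\eta)$. Thus $|\rho\circ\Phi|\lesssim\delta$ on a set $E\subset B_{1/2}$ of measure $|B_{1/2}|/2$. By Cho's theorem \cite{Cho}, the Kobayashi length of $v$ at $w\in V_0\cap\Omega$ is $\gtrsim|v|\delta(w)^{-\varepsilon_0}$ for some $\varepsilon_0>0$. Therefore $|\Phi'|\lesssim\delta^{\varepsilon_0}$ on $E$, and the Remez inequality gives (1).

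(2) Let $T$ be the Taylor polynomial of $\rho$ at $z$ of order $N\ge2/\varepsilon_0$. By (1), $(\rho-T)\circ\Phi=O(\delta^2)$ in $C^k(B_A)$. The polynomial $T\circ\Phi$ is $O(\delta)$ on $E$, so its coefficients are $O(\delta)$.

(3) By (2) there is a fixed $r>0$ such that $\Phi(x)+\delta e\in\Omega$ for $|x|,|e|<2r$. The holomorphic function $f(x,e)=J\Phi\cdot k_z(\Phi(x)+\delta e)$ is bounded for $|x|,|e|<r$, by the mean value inequality in $x$, and $|f(0,0)|\ge\sqrt c$. So $|f|\ge\sqrt c/2$ for $|x|,|e|<r_1$, with $r_1>0$ fixed. As $\|k_z\|=1$, the union of the sets $\Phi(B_{r_1})+\delta e$, $|e|<r_1$, has volume at most $4c^{-1}|J\Phi|^2$. Each of these sets has volume $|B_{r_1}||J\Phi|^2$.

Fix a unit vector $e$ and an integer $N\ge8/(c|B_{r_1}|)$. Among the $N$ translates of $\Phi(B_{r_1})$ by $\delta jr_1e/N$, $0\le j<N$, two must overlap in volume $\gtrsim|J\Phi|^2$. By Lemma \ref{lem:remez}, $G_\Phi(\cdot,se)$ is bounded for some $s\in[r_1/N,r_1]$. So are its iterates $G_\Phi(\cdot,jse)$, $0\le j\le d$. Since $G_\Phi$ has degree at most $d$ in its second variable, Lagrange interpolation bounds $G_\Phi(\cdot,\zeta e)$ for $|\zeta|\le1$, uniformly in $e$.
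\end{proof}

\subsection{Limit models}

Let $\Phi_j$ be cells at $z_j\in V$ with $\delta(z_j)\to0$. Along a subsequence, $z_j\to p$, $G_{\Phi_j}\to G$, and $R_{\Phi_j}$ converges in $C^\infty_{\rm loc}$ to a real polynomial $R$ with $R(0)<0$. The maps $G(\cdot,e)$ define an action of $(\C^n,+)$ by polynomial automorphisms, and
\[
R(G(x,e))=R(x)+d\rho_p(e).
\]
Hence $R$ has no critical point, and these automorphisms permute its level sets transitively. They also identify $\C^n$ with $\{R=0\}\times\mathbb R$. So $D=\{R<0\}$ is connected, and its boundary is smooth and pseudoconvex. We call $D$ a \emph{model}.

\begin{lemma}\label{lem:dense}
A model $D$ has $(d^2,c)$-cells at a dense set of points.
\end{lemma}

\begin{proof}
Let $K_j$ be the Bergman kernel of $\Omega_j=\Omega_{\Phi_j}$, and $k^j_w$ its normalization. Each compact subset of $D$ lies in $\Omega_j$ for large $j$, so we may assume that $K_j\to K_\infty$ locally uniformly on $D\times D$. Fatou's lemma gives $\|K_\infty(\cdot,w)\|^2_{L^2(D)}\le K_\infty(w,w)$, whence $K_\infty(w,w)\le K_D(w,w)$. Since $K_\infty(0,0)\ge c$, analyticity shows that $K_\infty(w_0,w_0)>0$ for a dense set of $w_0$.

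Fix such a $w_0$ and a small ball $U$ centered at it. For large $j$ and all $w\in U$ we have
\[
K_j(w,w)\simeq1,\qquad \|k^j_w-k^j_{w_0}\|\le\sqrt{c_0}/2.
\]
Here and below, constants depend on $U$ but not on $j$. Each $w\in U$ is the center of a $(d^2,c)$-cell $\Theta_w$ of $\Omega_j$, and $|J\Theta_w|\simeq1$. Put $Q_w=\Theta_w(B_{1/2})$ and $g=k^j_{w_0}$. By \eqref{eq:mass}, $\int_{Q_w}|g|^2\ge c_0/4$ and $|g|^2\le C$ on $Q_w$. If $N$ of the sets $Q_w$ overlap pairwise in measure at most $\kappa$, then
\[
1\ge Nc_0/4-CN^2\kappa.
\]
Fix $N_0>8/c_0$, and then $\kappa<\inf|Q_w|$ with $CN_0^2\kappa<1$. A maximal such family $Q_{w_1},\dots,Q_{w_N}$ has $N<N_0$.

For each $w\in U$ there is $i$ with $|Q_w\cap Q_{w_i}|>\kappa$. By Lemma \ref{lem:remez}, $\Theta_{w_i}^{-1}\Theta_w$ is bounded, so $w\in\Theta_{w_i}(B_A)$ with $A$ fixed. One of the sets $\Theta_{w_i}(B_A)$ therefore covers a part of $U$ of measure at least $|U|/N_0$. By Lemma \ref{lem:remez} applied to its inverse, this $\Theta_{w_i}$ is bounded independently of $j$.

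A limit point $\Theta\in\A_{d^2}$ of these maps has $w=\Theta(0)\in\overline U$ and $K_D(w,w)|J\Theta|^2\ge c$. Moreover $R\le0$ on the open set $\Theta(B_1)$. As $R$ has no critical point, $\Theta(B_1)\subset D$.
\end{proof}

\begin{lemma}\label{lem:tight}
Let $D$ be a model and $w_j\in D$, with $K_D(w_j,w_j)>0$. If $k_{w_j}$ converges in $L^2(D)$, then $(w_j)$ is bounded and $\inf_jK_D(w_j,w_j)>0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dense} and continuity, we may move the $w_j$ slightly and assume that they are centers of $(d^2,c)$-cells $\Theta_j$. Put $Q_j=\Theta_j(B_{1/2})$. There is a compact $E\subset D$ such that $\int_{D\setminus E}|k_{w_j}|^2<c_0/2$ for all $j$. Then $\int_{Q_j\cap E}|k_{w_j}|^2\ge c_0/2$.

The $k_{w_j}$ are uniformly bounded on $E$, so $|Q_j\cap E|\gtrsim1$. The second part of \eqref{eq:mass} gives $|E||J\Theta_j|^{-2}\gtrsim1$, and so $K_D(w_j,w_j)\gtrsim1$. Finally Lemma \ref{lem:remez}, applied to $\Theta_j^{-1}$ on $Q_j\cap E$, shows that $w_j=\Theta_j(0)$ is bounded.
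\end{proof}

\begin{proposition}\label{prop:nodisc}
If $D=\{R<0\}$ is a model, no level set of $R$ contains a nonconstant holomorphic disc.
\end{proposition}

\begin{proof}
Let $\varphi$ be a holomorphic map from a punctured disc around $0$ into $D$. Suppose that $K_D(\varphi(t),\varphi(t))$ is $O(|t|^{-N})$ for some $N$ and is not identically zero. The $L^2(D)$-valued antiholomorphic function $t\mapsto K_D(\cdot,\varphi(t))$ has at most a pole at $0$. So it equals $\bar t^{\,m}(v+O(|t|))$ with $m\in\mathbb Z$ and $v\ne0$, and $k_{\varphi(t)}$ converges as $t\to0^+$. By Lemma \ref{lem:tight},
\begin{equation}\label{eq:curve}
\varphi(t)\text{ stays bounded and }K_D(\varphi(t),\varphi(t))\gtrsim1\quad\text{as }t\to0^+.
\end{equation}
Through every point of $D$ passes a small linear disc on which $K_D(w,w)\not\equiv0$. Hence \eqref{eq:curve} shows that $K_D(w,w)>0$ everywhere.

Suppose now that a level set, which we may take to be $\{R=-1\}$, contains a nonconstant disc $\psi$. Write $R(x)=\widetilde R(x,\bar x)$ with $\widetilde R$ a holomorphic polynomial. Polarization gives $\widetilde R(\psi(s),\overline{\psi(t)})=-1$ for all $s,t$. Arguing in one variable at a time, we get $\widetilde R(x,\bar y)=-1$ for all $x,y$ in the Zariski closure of the disc. Thus $\{R=-1\}$ contains an affine algebraic curve.

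Let $\varphi$ parametrize a branch at infinity of this curve, so that $\varphi$ has a pole at $0$. Since $\nabla R$ grows polynomially, the distance from $\varphi(t)$ to $\partial D$ is at least a power of $|t|$. Hence $0<K_D(\varphi(t),\varphi(t))\lesssim|t|^{-N}$ for some $N$. This contradicts \eqref{eq:curve}.
\end{proof}

\subsection{Comparison of cells}

\begin{proposition}\label{prop:compare}
Given $A$, $d_1$ and $\kappa>0$, there are $C,t>0$ with the following property. Let $\Phi$ be a cell at $z\in V\cap\Omega$ with $\delta(z)$ small. Let $\theta:\C^n\to\C^n$ be polynomial of degree at most $d_1$, with $\theta(B_1)\subset\Omega_\Phi$ and $|\theta(0)|\le A$. Then $\|\theta\|\le C$. If moreover $R_\Phi(\theta(0))\ge-t$, then $\|\theta-\theta(0)\|\le\kappa$.
\end{proposition}

\begin{proof}
If the first assertion fails, there are cells $\Phi_j$ converging to a model $\{R<0\}$ and maps $\theta_j$ with $\|\theta_j\|\to\infty$. Choose $r_j$ with $\|\theta_j(r_j\,\cdot)-\theta_j(0)\|=1$. Then $r_j\to0$, because the degrees are bounded. A limit point $\theta$ of $\theta_j(r_j\,\cdot)$ is nonconstant, and $-(-R\circ\theta)^\eta$ is plurisubharmonic and nonpositive on all of $\C^n$. So $R\circ\theta$ is constant, contrary to Proposition \ref{prop:nodisc}.

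If the second assertion fails, the $\theta_j$ themselves have a nonconstant limit point $\theta$ with $R(\theta(0))=0$. The maximum principle for $-(-R\circ\theta)^\eta$ gives $R\circ\theta=0$ on $B_1$, with the same contradiction.
\end{proof}

\section{Structure of homogeneous space}\label{sec:hom}

For $p\in V\cap\partial\Omega$ and small $\delta$, choose a cell $\Psi_{p,\delta}$ at $p-\delta\nu(p)$, and put
\[
\Phi_{p,\delta}=\Psi_{p,\delta}+\delta\nu(p),\qquad R_{p,\delta}=\delta^{-1}\rho\circ\Phi_{p,\delta},\qquad \Vol(p,\delta)=|J\Phi_{p,\delta}|^2.
\]
Thus $\Phi_{p,\delta}(0)=p$. We write $\Omega_{p,\delta}=\{R_{p,\delta}<0\}$.

\begin{proposition}\label{prop:charts}
There is $\varepsilon\in(0,1/2]$ such that, for every $A\ge1$:
\begin{enumerate}
\item[(a)] $R_{p,\delta}$ is bounded in each $C^k(B_A)$, $|\nabla R_{p,\delta}|\gtrsim1$ on $B_A$, and the map $(x,e)\mapsto\Phi_{p,\delta}^{-1}(\Phi_{p,\delta}(x)+\delta e)$ has bounded coefficients;
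\item[(b)] the automorphisms $\Phi_{p,\delta}^{-1}\Phi_{q,\delta'}$, for $q\in\partial\Omega\cap\Phi_{p,\delta}(B_A)$ and $\delta/A\le\delta'\le A\delta$, form a bounded family;
\item[(c)] $\|\Phi_{p,\delta}^{-1}\Phi_{p,t\delta}\|\lesssim t^\varepsilon$ for $0<t\le1$, and $\|\Phi_{p,\delta}-p\|\lesssim\delta^\varepsilon$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Psi=\Psi_{p,\delta}$, $G=G_\Psi$ and $\nu=\nu(p)$. Then $\Phi_{p,\delta}=\Psi\circ G(\cdot,\nu)$, and the map in (a) is $G$. The upper bounds in (a) follow from Lemma \ref{lem:scale}. The lower bound holds because the derivative of $s\mapsto R_{p,\delta}(G(x,s\nu))$ at $s=0$ is $(\partial_\nu\rho)(\Phi_{p,\delta}(x))\simeq1$.

For (b), let $w=q-\delta'\nu(q)$ and $\theta=\Psi^{-1}\Psi_{q,\delta'}$. By (a), $\theta(0)=\Psi^{-1}(w)$ is bounded, so $\|\theta\|\lesssim1$ by Proposition \ref{prop:compare}. Since $-R_\Psi(\theta(0))\gtrsim1$, a ball of fixed radius around $\theta(0)$ lies in $\Omega_\Psi$. Hence
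\[
K(w,w)|J\Psi|^2\lesssim1\lesssim K(w,w)|J\Psi_{q,\delta'}|^2.
\]
So $|J\theta|\gtrsim1$, and Lemma \ref{lem:remez} applies.

For (c), let $\theta=\Psi^{-1}\Psi_{p,t\delta}$. Then $\theta(0)$ is bounded and $R_\Psi(\theta(0))=O(t)$. The map $\Phi_{p,\delta}^{-1}\Phi_{p,t\delta}=G(\theta(\cdot),(t-1)\nu)$ fixes $0$. By Proposition \ref{prop:compare} there is $t_0\in(0,1)$ such that, for $t=t_0$ and all small $\delta$, it sends $B_1$ into $B_{1/2}$. The Schwarz lemma and iteration give $\|\Phi_{p,\delta}^{-1}\Phi_{p,t_0^k\delta}\|\le2^{-k}$. Together with (b), this proves the first bound. The second follows by fixing the larger scale.
\end{proof}

For $p,q\in\partial\Omega$ and $z,w\in\overline\Omega$ near $p_0$, define
\[
\gamma(p,q)=\inf\{\delta:\ q\in\Phi_{p,\delta}(B_1)\},\qquad \tau(z,w)=\delta(z)+\delta(w)+\gamma(\pi(z),\pi(w)).
\]

\begin{theorem}\label{thm:hom}
Near $p_0$, $\gamma$ is a pseudo-distance on $\partial\Omega$, and $|p-q|^{1/\varepsilon}\lesssim\gamma(p,q)\lesssim|p-q|$. Its balls $\mathcal B(p,\delta)$ satisfy
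\[
\sigma(\mathcal B(p,\delta))\simeq\Vol(p,\delta)/\delta,\qquad \Vol(p,2\delta)\simeq\Vol(p,\delta).
\]
Moreover, let $p=\pi(z)$, $\tau=\tau(z,w)>0$, $x=\Phi_{p,\tau}^{-1}(z)$ and $y=\Phi_{p,\tau}^{-1}(w)$. Then
\begin{equation}\label{eq:sep}
|x|+|y|\lesssim1,\qquad |R_{p,\tau}(x)|+|R_{p,\tau}(y)|+|x-y|\gtrsim1.
\end{equation}
In particular $|z-w|\lesssim\tau^\varepsilon$.
\end{theorem}

\begin{proof}
By (b) and (c), $q\in\Phi_{p,\delta}(B_A)$ implies $\gamma(p,q)\lesssim\delta$, and $\gamma(p,q)\le\delta$ implies $q\in\Phi_{p,\delta}(B_C)$. Quasi-symmetry, the quasi-triangle inequality and doubling then follow from (b). The comparison with $|p-q|$ follows from (a) and (c). The coarea formula and (a) give $\sigma(\partial\Omega\cap\Phi_{p,\delta}(B_A))\simeq\Vol(p,\delta)/\delta$.

By (a), $x$ is within $O(\delta(z)/\tau)$ of $0$, and $y$ is within $O(\delta(w)/\tau)$ of $\Phi_{p,\tau}^{-1}(\pi(w))$. This gives the first part of \eqref{eq:sep}. If the sum in the second part were small, we would have $\gamma(p,\pi(w))\ge\tau/2$, while $\Phi_{p,\tau}^{-1}(\pi(w))$ would be close to $0$. By (b) we would get $\pi(w)\in\Phi_{p,\tau/4}(B_1)$, a contradiction.
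\end{proof}

When integrating, we replace $\gamma$ by an equivalent pseudo-distance with open balls \cite{MS}.

\section{Adapted plurisubharmonic functions}\label{sec:psh}

\subsection{Existence for saturated domains}\label{ssec:psh}

\begin{theorem}\label{thm:psh}
For every $A\ge1$ and small $\delta$ there is a plurisubharmonic $H_\delta\in C^\infty(\overline\Omega)$ with $0\le H_\delta\lesssim1$ and the following property. For every $p\in\partial\Omega$ in a fixed neighborhood of $\overline W$, the function $H_\delta\circ\Phi_{p,\delta}$ has bounded derivatives of each order on $B_A\cap\overline{\Omega_{p,\delta}}$, and satisfies $\Hess(H_\delta\circ\Phi_{p,\delta})\ge1$ there.
\end{theorem}

\begin{proof}
\emph{Step 1.} The limits of the $R_{p,\delta}$ as $\delta\to0$ form a compact set of polynomials. Let $R$ be one of them. The smooth pseudoconvex algebraic hypersurface $\{R=0\}$ contains $0$, and it contains no disc by Proposition \ref{prop:nodisc}. So it is of finite type \cite{DA}. By Catlin's theorem (\cite{Ca84}, \cite[Theorem 9.2]{Ca87}), there is $r\in(0,1)$ such that $\{R=0\}\cap\overline{B_r}$ has property (P): near this set there are smooth functions with values in $[1,2]$ and arbitrarily large Hessian. Choose one, $\lambda$, and $t>0$ with
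\[
1\le\lambda\le2,\quad\Hess\lambda\ge4r^{-2}\qquad\text{on }\{|x|\le r,\ |R|\le3t\}.
\]
By compactness there are finitely many such data $(R,r,t,\lambda)$ so that every $R'=R_{p,\delta}$, $\delta$ small, satisfies $\sup_{B_1}|R'-R|<t$ for one of them.

Let $g$ be smooth and convex, zero on $(-\infty,0]$, with $g'>0$ on $(0,\infty)$. Put
\[
h_0=g\bigl(\lambda-3|x|^2/r^2-2(-R'/t)^\eta\bigr)\qquad\text{on }\{|x|<r,\ -2t<R'<0\}.
\]
This function vanishes near $|x|=r$ and where $R'\le-t$. Extended by zero, it is smooth, bounded and plurisubharmonic on $\Omega_{p,\delta}$. Define $t'$ by $2(t'/t)^\eta=1/8$. Then $\Hess h_0\ge g'(1/8)$ on $\{|x|\le r/2,\ -t'\le R'<0\}$.

\emph{Step 2.} Given $A'$, perform Step 1 at the scale $\Lambda\delta$, with $\Lambda$ a large constant. Put
\[
h_{p,\delta}(z)=h_0\bigl(\Phi_{p,\Lambda\delta}^{-1}(z-\delta\nu(p))\bigr)
\]
for $z\in\overline\Omega$ near $p$, and $h_{p,\delta}=0$ elsewhere. For these $z$ we have $-\rho(z-\delta\nu(p))\gtrsim\delta$. So by Proposition \ref{prop:charts}, $h_{p,\delta}$ is smooth and plurisubharmonic on $\overline\Omega$, is supported in $\Phi_{p,\delta}(B_C)$, and has bounded derivatives in the chart $\Phi_{p,\delta}$.

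By (a) and (c), for $\Lambda$ large the automorphism $x\mapsto\Phi_{p,\Lambda\delta}^{-1}(\Phi_{p,\delta}(x)-\delta\nu(p))$ sends $B_{A'}\cap\overline{\Omega_{p,\delta}}$ into the set where $\Hess h_0\ge g'(1/8)$. By (a) and (b) these automorphisms form a bounded family. Hence $\Hess(h_{p,\delta}\circ\Phi_{p,\delta})\gtrsim1$ on $B_{A'}\cap\overline{\Omega_{p,\delta}}$.

\emph{Step 3.} Let $(p_k)$ be a maximal family, $\delta$-separated for $\gamma$, in a boundary neighborhood of $\overline W\cap\partial\Omega$. Put $H_\delta=C\sum_kh_{p_k,\delta}$. The supports have bounded overlap by Theorem \ref{thm:hom}. For $A'$ large, each $\Phi_{p,\delta}(B_A)$ lies in some $\Phi_{p_k,\delta}(B_{A'})$. Property (b) transfers the estimates of Step 2 to the chart $\Phi_{p,\delta}$.
\end{proof}

\subsection{The case of geometrically separated domains}

Here we use the terminology of \cite{CD}. If $\Omega$ is geometrically separated at $p_0$, let $F_i(p,\delta)=F(L_i^{p,\delta},p,\delta)$, $i<n$, be the weights of the extremal basis at $(p,\delta)$, and let $F_n=\delta^{-2}$. The next theorem replaces the sufficient condition of \cite[Theorem 5.1]{CD} by a characterization.

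\begin{theorem}\label{thm:cgs}
Let $\Omega$ be geometrically separated at $p_0$. Then $\Omega$ is completely geometrically separated at $p_0$, for the same bases, if and only if
\begin{equation}\label{eq:diag}
K(z,z)\gtrsim\prod_{i=1}^nF_i(\pi(z),\delta(z))\quad\text{near }p_0.
\end{equation}
In that case $\Omega$ is saturated at $p_0$.
\end{theorem}

\begin{proof}
Necessity is \cite[Theorem 6.1(1)]{CD}. Assume \eqref{eq:diag}. The adapted coordinates of \cite[Theorem 3.1]{CD} are polynomial automorphisms of bounded degree with Jacobian $\simeq1$. Let $\Xi_{p,\delta}$ be the inverse of the coordinate map, composed with the dilation by $c_1F_i^{-1/2}$ in the $i$-th variable, where $c_1$ is small. Then $|J\Xi_{p,\delta}|^2\simeq\prod F_i^{-1}$.

By \cite[Proposition 3.6(5)]{CD}, the defining function with unit gradient on $\partial\Omega$ is at most $\delta/2$ in modulus on $\Xi_{p,\delta}(B_1)$. So $\Xi_{p,\delta}-\delta\nu(p)$ maps $B_1$ into $\Omega$, and it is a cell by \eqref{eq:diag}. Hence $\Omega$ is saturated, and we may take $\Phi_{p,\delta}=\Xi_{p,\delta}$.

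For a large constant $\Lambda$, every $q\in\Omega$ near $p_0$ with $\delta(q)\le3\delta$ lies in $\Phi_{\pi(q),\Lambda\delta}(B_{1/2})$. In that chart, by \cite[Proposition 3.6(1)]{CD}, the fields $F_i^{-1/2}L_i$, $1\le i\le n$, have $C^2$-bounded coefficients and a bounded inverse matrix. By extremality and \cite[Proposition 3.6(3)]{CD}, $F(\sum a_iL_i,q,\delta)\simeq\sum|a_i|^2F_i$. Theorem \ref{thm:psh} therefore says that a constant multiple of $H_{\Lambda\delta}$ satisfies the three conditions of \cite[Definition 5.1]{CD}.
\end{proof}

\section{Applications to complex analysis}\label{sec:app}

\subsection{Statements of the results}

\begin{theorem}\label{thm:kernel}
Let $\Omega$ be saturated at $p_0$. There is a neighborhood $W$ of $p_0$ such that the following holds for $z,w\in W\cap\Omega$, with $p=\pi(z)$, $\tau=\tau(z,w)$ and $\Phi=\Phi_{p,\tau}$.
\begin{enumerate}
\item $K(z,z)\simeq\Vol(p,\delta(z))^{-1}$.
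\item For all multi-indices $\alpha,\beta$, at $(x,y)=(\Phi^{-1}(z),\Phi^{-1}(w))$,
\[
\bigl|\partial_x^\alpha\partial_{\bar y}^\beta\,K(\Phi(x),\Phi(y))\bigr|\lesssim\Vol(p,\tau)^{-1}.
\]
In particular $|\nabla_z^k\nabla_w^lK(z,w)|\lesssim\tau^{-k-l}\Vol(p,\tau)^{-1}$.
\item The Bergman and Kobayashi lengths of a vector $v$ at $z$ are comparable to $|\Psi_{p,\delta(z)}'(0)^{-1}v|$. So is the Carath\'eodory length, if all boundary points of $\Omega$ are of finite type.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:proj}
Let $\Omega$ be of finite type and saturated at $p_0$. There is a neighborhood $W$ of $p_0$ such that, for $\chi\in C_c^\infty(W)$, $1<p<\infty$, $s\ge0$ and $\alpha>0$:
\begin{enumerate}
\item $f\mapsto P_B(\chi f)$ is bounded on $L^p_s(\Omega)$ and on $\Lambda_\alpha(\Omega)$;
\item $f\mapsto P_S(\chi f)$ is bounded on $L^p_s(\partial\Omega)$ and on $\Lambda_\alpha(\partial\Omega)$;
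\item if $\alpha<\varepsilon$ and $h$ is $P_B(\chi f)$ or $P_S(\chi f)$, then
\[
|h(z)-h(w)|\lesssim\|f\|_{\Lambda_\alpha}\tau(z,w)^\alpha\qquad(z,w\in W\cap\overline\Omega).
\]
\end{enumerate}
If $\Omega$ is saturated at every boundary point, $P_B$ and $P_S$ themselves satisfy these estimates.
\end{theorem}

For a completely geometrically separated domain, the lemma in \cite[Section 4.2]{CD} gives Proposition \ref{prop:charts}(c) with $\varepsilon=1/M$. So (3) covers the range $\alpha<1/M$ of \cite[Theorem 6.3]{CD}.

\begin{remark}
The local theorem \cite[Theorem 6.4]{CD} assumes strong extremality, but finite type only at $p_0$. Its proof reduces the statement to a small domain $D\subset\Omega$ of finite type which coincides with $\Omega$ near $p_0$. Since $K_D\ge K_\Omega$ on the diagonal and cells shrink to points, saturation at $p_0$ passes from $\Omega$ to $D$. Hence that theorem holds at every saturated point, and in particular without strong extremality for all completely geometrically separated domains.
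\end{remark}

\subsection{Proof of Theorem \ref{thm:kernel}}

Part (1) is the definition of a cell.

(2) We work on $\Omega'=\Omega_{p,\tau}$, with $R=R_{p,\tau}$, in a ball $B_A$ large enough for \eqref{eq:sep}. Let $\mathcal N$ and $P$ be the $\dbar$-Neumann operator on $(0,1)$-forms and the Bergman projection of $\Omega'$.

For small $t$ put $\lambda_t=H_{t\tau}\circ\Phi$. Let $\xi\in B_{2A}$ with $-t<R(\xi)\le0$, and let $q=\pi(\Phi(\xi))$. By (a), $\Phi(\xi)\in\Phi_{q,t\tau}(B_{A'})$ with $A'$ fixed. By (b) and (c), the derivative of $\Phi^{-1}\Phi_{q,t\tau}$ is $O(t^\varepsilon)$ on $B_{A'}$. Thus $\lambda_t$ is bounded and plurisubharmonic, and
\[
\Hess\lambda_t\gtrsim t^{-2\varepsilon}\quad\text{on }B_{2A}\cap\{-t<R\le0\}.
\]
By \cite[Theorem 2.2]{Ca87}, such a family gives a subelliptic estimate of order $\varepsilon$. By \cite{KN}, this in turn gives
\begin{equation}\label{eq:KN}
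\|\chi_1\mathcal Ng\|_{W^k}\lesssim\|\chi_2g\|_{W^k}+\|\chi_2\mathcal Ng\|_{L^2}
\end{equation}
for cutoffs supported in $B_A$, with $\chi_2=1$ near the support of $\chi_1$. The constants in these two theorems depend only on $k$, the cutoffs, the bounds for $\lambda_t$, and the bounds for $R$ in (a). They are therefore uniform, as in the scaling arguments of \cite{Mc94,CD}.

The weighted Kohn--Morrey inequality with the bounded weight $H_\tau\circ\Phi$ (see \cite{Ca84}) gives $\|u\|^2_{L^2(B_A\cap\Omega')}\lesssim\|\dbar u\|^2+\|\dbar^*u\|^2$. Taking $u=\mathcal Ng$, we obtain
\begin{equation}\label{eq:L2}
\|\mathcal Ng\|_{L^2(B_A\cap\Omega')}\lesssim\|g\|_{L^2}\qquad\text{if $g$ is supported in }B_A.
\end{equation}

We must bound the derivatives of $K_{\Omega'}$ at $(x,y)$. If $|x-y|$ is less than a small constant, \eqref{eq:sep} shows that both points are at distance $\gtrsim1$ from $\partial\Omega'$, and Cauchy's estimates suffice.

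Otherwise we follow Kerzman \cite{Ke}. Take disjoint balls $U_x,U_y$ of fixed radius centered at $x,y$. Let $\phi\ge0$ be radial about $y$, of integral $1$, with very small support in $\Omega'$. Put $f=\partial_{\bar y}^\beta\phi$ and $u=\mathcal N\dbar f$. Then $Pf=\pm\partial_{\bar y}^\beta K_{\Omega'}(\cdot,y)$, and $Pf=-\dbar^*u$ on $U_x$. If $g$ is supported in $U_x$, then \eqref{eq:KN}, \eqref{eq:L2} and the Sobolev lemma bound all derivatives of $\mathcal Ng$ near $y$ by $C\|g\|_{L^2}$. Hence
\[
|\langle u,g\rangle|=|\langle\dbar f,\mathcal Ng\rangle|\lesssim\|g\|_{L^2},
\]
that is, $\|u\|_{L^2(U_x\cap\Omega')}\lesssim1$. A second use of \eqref{eq:KN} bounds all derivatives of $u$ at $x$. This proves the first estimate in (2). The second follows, because (a) gives $|\nabla^k\Phi^{-1}|\lesssim\tau^{-k}$ at $z$ and $w$.

(3) Let $\Psi=\Psi_{p,\delta(z)}$. We must show that the metrics of $\Omega_\Psi$ at $0$ are comparable to $|v|$. The upper bounds follow from $B_1\subset\Omega_\Psi$ and $K_{\Omega_\Psi}(0,0)\ge c$.

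Let $\chi\in C_c^\infty(B_{1/2})$ equal $1$ near $0$. For suitable constants, the function $\psi=\chi\log|x|+C\,H_{\delta(z)}\circ\Psi-C'$ is negative and plurisubharmonic on $\Omega_\Psi$. It satisfies $\Hess\psi\ge1$ on $B_{1/2}$, and $\psi=\log|x|+O(1)$ near $0$. The Schwarz lemma for subharmonic functions gives the lower bound for the Kobayashi metric. H\"ormander's theorem with the weight $2(n+1)\psi$ gives holomorphic functions of bounded $L^2$ norm with any prescribed bounded $1$-jet at $0$. This gives the lower bound for the Bergman metric.

For the Carath\'eodory metric, let $|v|=1$ and consider
\[
f(x)=\sum_j\bar v_j\,\partial_{\bar y_j}\frac{K_{\Omega_\Psi}(x,y)}{K_{\Omega_\Psi}(0,y)}\Big|_{y=0}.
\]
Then $f(0)=0$, and $\partial_vf(0)$ is the square of the Bergman length of $v$. Where $\Psi(x)\in W$, we have $|f(x)|\lesssim1$ by (2) and Proposition \ref{prop:charts}(c). Elsewhere, for $z$ in a smaller neighborhood, the same bound holds because $K$ is smooth off the boundary diagonal \cite{Be86}. \qed

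\subsection{Proof of Theorem \ref{thm:proj}}

On a domain of finite type, $P_B$ and $P_S$ preserve smoothness up to the boundary, and their kernels are smooth off the boundary diagonal \cite{Ca87,KN,Be86,Ko85,Bo}. So we may assume that $f$ is supported in a fixed compact subset of $W$, and estimate its projection in $W$ only. The global statement then follows by a partition of unity.

\subsubsection{Positive operators}

Write the points of a collar as $\xi-t\nu(\xi)$, with $\xi\in\partial\Omega$ and $0<t<t_0$. Let $Z$ be $L^\infty$, $L^p(dV/\delta)$, or $X_p=L^p(d\sigma;L^2(dt/t))$. For $a,b>0$ and $z\in W\cap\Omega$ put
\[
\mathcal K_{a,b}g(z)=\int_{W\cap\Omega}\frac{\delta(z)^a\delta(w)^b}{\tau^{a+b}\,\sigma(\mathcal B(\pi(z),\tau))}\,g(w)\,\frac{dV(w)}{\delta(w)},\qquad\tau=\tau(z,w).
\]

\begin{lemma}\label{lem:schur}
$\mathcal K_{a,b}$ is bounded on each of the spaces $Z$.
\end{lemma}

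\begin{proof}
Let $A_r$ denote the average over balls $\mathcal B(\cdot,r)$. A dyadic decomposition in $\tau$ gives, for $g\ge0$,
\[
\mathcal K_{a,b}g(\xi,t)\lesssim\int\min\{(t/t')^a,(t'/t)^b\}\sum_{j\ge0}2^{-j(a+b)}A_{2^j\max(t,t')}[g(\cdot,t')](\xi)\,\frac{dt'}{t'}.
\]
So $\mathcal K_{a,b}1\lesssim1$. The adjoint for $dV/\delta$ is comparable to $\mathcal K_{b,a}$, and Schur's test settles $L^p(dV/\delta)$, including $X_2$.

Let $p>2$, and let $0\le\phi\in L^{(p/2)'}(d\sigma)$. By the Cauchy--Schwarz inequality,
\[
\iint|\mathcal K_{a,b}g|^2\phi\,d\sigma\frac{dt}t\lesssim\iint|g|^2\,\mathcal K_{b,a}\phi\,d\sigma\frac{dt}t\lesssim\iint|g|^2\,\mathcal M\phi\,d\sigma\frac{dt}t.
\]
Here $\mathcal M$ is the maximal operator of the balls $\mathcal B$, which is bounded on $L^{(p/2)'}$ by Theorem \ref{thm:hom}. This proves the bound on $X_p$. The case $p<2$ follows by duality.
\end{proof}

\subsubsection{The Bergman projection}

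Let $r$ be a smooth defining function equal to $-\delta$ on the collar. Put $n_j=4\,\partial r/\partial\bar z_j$, $N=\sum n_j\partial_j$ and $N^\dagger F=\sum\partial_j(n_jF)$. Then $Nr=1$ on the collar. For $F,g$ smooth on $\overline\Omega$ with $g$ holomorphic,
\begin{equation}\label{eq:green}
\int_\Omega(N^\dagger F)\,\bar g\,dV=\int_{\partial\Omega}F\bar g\,d\sigma.
\end{equation}
For $F$ supported in the collar, this gives $(j+1)P_B(r^jF)=-P_B(r^{j+1}N^\dagger F)$. Let $\chi_0$ be supported in the collar and equal to $1$ near $\partial\Omega$. Following Bell \cite{Be81}, put
\[
T_mF=(1-\chi_0)F+\frac{(-r)^m}{m!}(N^\dagger)^m(\chi_0F).
\]
This differential operator has order $m$ and coefficients $O(\delta^m)$, and $P_BT_m=P_B$. By Theorem \ref{thm:kernel}, for $l>s>-1$,
\begin{equation}\label{eq:PB}
\delta^{l-s}|\nabla^lP_Bf|\lesssim\mathcal K_{l-s,\,1+s}\bigl(\delta^{-s}|T_mf|\bigr)\quad\text{on }W\cap\Omega.
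\end{equation}

Take $l=m=k$, $s=k-1/p$ and $Z=L^p(dV/\delta)$. This gives the bound on $L^p_k(\Omega)$ for integers $k\ge0$, and interpolation gives all real orders.

For $f\in\Lambda_\alpha$, fix an integer $k>\alpha$ and a point $z$, and put $t=\delta(z)$. By mollification, $f=f_1+f_2$ with $\|f_1\|_\infty\lesssim t^\alpha$ and $\|f_2\|_{C^k}\lesssim t^{\alpha-k}$. Apply \eqref{eq:PB} with $l=k+1$, taking $m=s=0$ for $f_1$ and $m=s=k$ for $f_2$. We get $|\nabla^{k+1}P_Bf(z)|\lesssim\delta(z)^{\alpha-k-1}$. The Hardy--Littlewood lemma completes the proof of (1).

\subsubsection{The Szeg\H o projection}

As in \cite{McS97}, we deduce its estimates from those of the Bergman kernel. Fix $s>0$ and an integer $l>s$. For $s'\le s$ put
\[
\nrm F_{s'}=\sum_{j\le l}\|\delta^{l-s'}\nabla^jF\|_Z,
\]
the norms being taken on the collar. We use the classical description of the boundary values $f$ of a harmonic function $U$ on a smooth domain (see \cite{St70,St72}). The quantity $\nrm U_s+\|f\|_{L^1}$ is equivalent to $\|f\|_{\Lambda_s}$ when $Z=L^\infty$. It is equivalent to $\|f\|_{L^p_s}$ when $Z=X_p$, $s$ is an integer and $l=s+1$; this is the Littlewood--Paley theorem for $\nabla^sU$. We work in one of these two cases.

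Let $f$ be smooth, and let $h$ be the holomorphic extension of $P_Sf$. Let $u$ be the Poisson integral of $f$, multiplied by a cutoff supported in $W$ and equal to $1$ near the support of $f$. It suffices to prove
\begin{equation}\label{eq:goal}
\nrm h_s\lesssim\nrm u_s+\|f\|_{L^1}.
\end{equation}
The left side is finite, since $h$ is smooth on $\overline\Omega$. Away from the support of $f$, all derivatives of $h$ are $O(\|f\|_{L^1})$.

Taking $g=K(\cdot,z)$ in \eqref{eq:green}, we find $P_BN^\dagger h=P_BN^\dagger u$. Also $P_BT_{l-1}\partial_jh=\partial_jh$. Hence, for $|\beta|=l$,
\[
N\partial^\beta h(z)=\int_\Omega\partial_z^\beta K(z,w)\bigl[T_{l-1}N^\dagger u(w)-E(z,w)\bigr]dV(w),
\]
where $E(z,w)=T_{l-1}N^\dagger h(w)-\sum_jn_j(z)T_{l-1}\partial_jh(w)$. By Leibniz's rule,
\[
|E(z,w)|\lesssim\delta(w)^{l-1}\Bigl(|z-w|\,|\nabla^lh(w)|+\sum_{j<l}|\nabla^jh(w)|\Bigr).
\]
Put $s'=\max(s-\varepsilon,s/2)$, so that $|z-w|\lesssim\tau^{s-s'}$. For $z$ near the support of $f$, Theorem \ref{thm:kernel} gives
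\begin{align*}
\delta^{l+1-s}|N\partial^\beta h|\lesssim{}&\mathcal K_{l+1-s,\,s}\Bigl(\delta^{l-s}\sum_{j\le l}|\nabla^ju|+\delta^{l-s}\sum_{j<l}|\nabla^jh|\Bigr)\\
&+\mathcal K_{l+1-s,\,s'}\bigl(\delta^{l-s'}|\nabla^lh|\bigr)+\delta^{l+1-s}\|f\|_{L^1}.
\end{align*}

On holomorphic functions, $N/2$ is the derivative along the normal lines. Hardy's inequality on these lines gives
\[
\|\delta^{l-s}\partial^\beta h\|_Z\lesssim\|\delta^{l+1-s}N\partial^\beta h\|_Z+\|f\|_{L^1}\qquad(|\beta|\le l).
\]
For $|\beta|<l$ the right side is $\lesssim\nrm h_{s'}+\|f\|_{L^1}$, because $s-1\le s'$. For $|\beta|=l$ we use the preceding estimate and Lemma \ref{lem:schur}. Altogether,
\[
\nrm h_s\lesssim\nrm u_s+\nrm h_{s'}+\|f\|_{L^1}.
\]
Splitting the collar at $\delta=t_1$ gives $\nrm h_{s'}\le t_1^{s-s'}\nrm h_s+C(t_1)\|f\|_{L^1}$. For $t_1$ small the first term is absorbed, and \eqref{eq:goal} follows.

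By approximation, $f\mapsto P_S(\chi f)$ is bounded on $\Lambda_\alpha$, and on $L^p_k$ for integers $k\ge1$. For $\chi,\chi'\in C_c^\infty(W)$, duality shows that $\chi'P_S\chi$ is also bounded on $L^p_{-k}$. Complex interpolation then gives every $L^p_s$, including $L^p$. This proves (2).

\subsubsection{The non-isotropic estimate}

By (1) and (2), $h$ is holomorphic and in $\Lambda_\alpha$; we normalize its norm to $1$. Put $\xi=\pi(z)$, $\nu=\nu(\xi)$ and $g=\partial_\nu h$, so that $|g|\lesssim\delta^{\alpha-1}$.

Let $C\tau\le t\le t_0$. By \eqref{eq:sep} and Proposition \ref{prop:charts}(c), the points $z-t\nu$ and $w-t\nu$ are the images under $\Psi_{\xi,t}$ of points of size $O((\tau/t)^\varepsilon)$. On a ball of fixed radius, $|g\circ\Psi_{\xi,t}|\lesssim t^{\alpha-1}$. Cauchy's estimate gives
\[
|g(z-t\nu)-g(w-t\nu)|\lesssim t^{\alpha-1}(\tau/t)^\varepsilon.
\]
The integral of the right side over $[C\tau,t_0]$ is $O(\tau^\alpha)$. The variation of $h$ on the two segments $0\le t\le C\tau$ is $O(\tau^\alpha)$. Finally $|h(z-t_0\nu)-h(w-t_0\nu)|\lesssim|z-w|\lesssim\tau^\varepsilon$. This proves (3). \qed

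\section{Examples and additional remarks}\label{sec:ex}

\subsection{Cyclic covers of convex domains}

For certain domains branched in one coordinate over strongly pseudoconvex ones, Gavosto \cite{Ga} obtained H\"older estimates for $\dbar$. Theorems \ref{thm:kernel} and \ref{thm:proj} apply to covers of convex domains.

\begin{proposition}\label{prop:cover}
Let $G\ni0$ be a smoothly bounded convex domain of finite type, and let $\Pi(z)=(z_1^m,z_2,\dots,z_n)$. Then $\Omega=\Pi^{-1}(G)$ is saturated at every boundary point.
\end{proposition}

\begin{proof}
The gauge of $G$ composed with $\Pi$ is plurisubharmonic and weighted homogeneous, so $\Omega$ is a smooth pseudoconvex domain. Its type is at most $m$ times that of $G$.

Fix $z=(z_1,z')\in\Omega$. By Frankel's theorem \cite{Fr} there is an affine automorphism $T$ with $T(\Pi(z))=0$ and $B_{c_n}\subset T(G)\subset\{\operatorname{Re}x_j<1,\ 1\le j\le n\}$. The function $\max_j\log|x_j/(2-x_j)|$, composed with $T\Pi$, is a lower bound for the pluricomplex Green function $g_z$ of $\Omega$. Hence $\{g_z<-\log3\}\subset(T\Pi)^{-1}(B_{\sqrt n})$. B\l ocki's inequality \cite{Bl}, $K(z,z)\ge e^{-2nt}|\{g_z<-t\}|^{-1}$ for $t\ge0$, gives
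\[
K(z,z)\gtrsim|(T\Pi)^{-1}(B_{\sqrt n})|^{-1}.
\]

After a unitary change of $x$, we have $T^{-1}(x)=(z_1^m+ax_1,\ z'+bx_1+Mx')$ with $a>0$ and $M$ invertible. Put $\ell=a(|z_1|+a^{1/m})^{1-m}$. The set $\{\zeta:|\zeta^m-z_1^m|<\sqrt n\,a\}$ has area $O(\ell^2)$, so $K(z,z)\gtrsim\ell^{-2}|\det M|^{-2}$. Define
\[
\Phi(y)=\bigl(\zeta,\ z'+b(\zeta^m-z_1^m)/a+c_1My'\bigr),\qquad\zeta=z_1+c_1\ell y_1.
\]
Then $\Phi\in\A_m$, $|J\Phi|=c_1^n\ell|\det M|$, and $T\Pi\Phi(y)=((\zeta^m-z_1^m)/a,\,c_1y')=O(c_1)$ on $B_1$. For a small constant $c_1$, $\Phi$ is a cell at $z$.
\end{proof}

\subsection{A saturated domain which is not completely geometrically separated}

\begin{proposition}
The domain
\[
\Omega=\{|z_2-z_1^2|^6+|z_2+z_1^2|^6+|z_3|^2<1\}\subset\C^3
\]
is saturated at every boundary point. It is not completely geometrically separated at $p_0=(0,0,1)$, for any choice of bases.
\end{proposition}

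\begin{proof}
The first assertion is Proposition \ref{prop:cover}. Suppose that the second fails. Let $E_0$ be the two-dimensional space of tangent vector fields which contains the extremal bases \cite[Definition 4.1]{CD}. Put $u=z_2-z_1^2$ and $v=z_2+z_1^2$. Up to a positive factor, the Levi form is
\[
c_{LL}=|L(u^3)|^2+|L(v^3)|^2+|Lz_3|^2.
\]

Fix $p\in\partial\Omega$ near $p_0$ with $u(p)=0\ne v(p)$. Near $p$, $(u,v^3,z_3)$ are coordinates. In these coordinates $\Omega$ contains a polydisc centered at $p-\delta\nu(p)$ with radii comparable to $\delta^{1/6},\delta^{1/2},\delta$. So \eqref{eq:diag} gives $F_1F_2\lesssim\delta^{-4/3}$. The Levi form does not vanish at $p$, so the larger weight is $\gtrsim\delta^{-1}$ and the smaller is $\lesssim\delta^{-1/3}$.

By the definition of the weights, the corresponding normalized field $L\in E_0$ satisfies $c_{LL}(p)=O(\delta^{2/3})$ and $L\bar Lc_{LL}(p)=O(\delta^{1/3})$. Letting $\delta\to0$, we find a normalized $L\in E_0$ for which both quantities vanish. If $g(p)=0$, then $L\bar L|g|^2=|Lg|^2+|\bar Lg|^2$ at $p$. It follows that $Lv=Lz_3=LLv=0$ at $p$.

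Letting $p\to p_0$, we get a nonzero $L\in E_0$ with $Lv=Lz_3=LLv=0$ at $p_0$. Exchanging $u$ and $v$, we get a nonzero $L'\in E_0$ with $L'u=L'z_3=L'L'u=0$ at $p_0$. Both $L(p_0)$ and $L'(p_0)$ are nonzero multiples of $\partial/\partial z_1$. Evaluation at $p_0$ is injective on $E_0$, so $L'$ is a constant multiple of $L$. Then $0=LL(v-u)(p_0)=4(Lz_1)^2(p_0)\ne0$, which is absurd.
\end{proof}

\subsection{Finite type is not enough}

The next examples resemble the domain on which Herbort \cite{He} found logarithmic growth of the Bergman kernel. We test the projections on monomials, a method used for nonsmooth Reinhardt domains (see \cite{Ze}).

\begin{theorem}\label{thm:counter}
The domains
\begin{align*}
\Omega_3&=\{|z_3|^2+|z_1|^8+|z_2|^8+|z_1z_2^2|^2<1\}\subset\C^3,\\
\Omega_4&=\Bigl\{|z_4|^2+\sum_{j\le3}|z_j|^8+|z_1z_2^2z_3|^2+\Bigl(\sum_{j\le3}|z_j|^2\Bigr)^5<1\Bigr\}\subset\C^4
\end{align*}
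are bounded, pseudoconvex, real-analytic and of finite type, and $\Omega_4$ is $h$-extendible at every boundary point. On each of them, $P_B$ and $P_S$ are unbounded on $L^p$ for every $p\in(1,\infty)\setminus\{2\}$.
\end{theorem}

\begin{proof}
Write either domain as $\{|z_n|^2+\psi(z')<1\}$. The defining function is a sum of squared moduli of monomials, with positive radial derivative on the boundary. So the boundary is real-analytic and pseudoconvex, hence of finite type \cite{DF78}.

The domain $\Omega_4$ is strongly pseudoconvex where $z'\ne0$. At a boundary point with $z'=0$ it is given by $2\operatorname{Re}\log z_4-\log(1-\psi)<0$. Here $-\log(1-\psi)\simeq|z'|^8$ is a sum of squared moduli of monomials. So the multitype and the D'Angelo types both equal $(1,8,8,8)$, which means that the point is $h$-extendible.

The orthogonal projection onto a monomial $e$ is obtained from $P_B$, or $P_S$, by averaging against a character of the torus. Its norm on $L^p$ is $\|e\|_p\|e\|_{p'}/\|e\|_2^2$. It suffices to show that this ratio is unbounded, and by symmetry we may take $p>2$. For a family $I=(I_q)_{q=p,p',2}$, write $\mathcal R(I)=I_p^{1/p}I_{p'}^{1/p'}/I_2$. Integrating in $z_n$, we find
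\begin{equation}\label{eq:mono}
\|z'^\alpha z_n^m\|_q^q\simeq m^{-\kappa}\int|z'^\alpha|^q(1-\psi)_+^{qm/2+\kappa}\,dV(z'),
\end{equation}
with $\kappa=1$ on the domain and $\kappa=0$ on its boundary. The factor $m^{-\kappa}$ cancels in $\mathcal R$.

\emph{A planar estimate.} Let $\psi_0(s,t)=s^4+t^4+st^2$ for $s,t>0$. Let $I_q=\iint t^{q/2}W_q\,ds\,dt$, where, for large $m$,
\[
\mathbf 1_{\{m\psi_0\le1\}}\lesssim W_q\lesssim(1+m\psi_0)^{-2}.
\]
Integrating first in $s$ gives
\[
I_2\lesssim\int_0^\infty t\min\Bigl(m^{-1/4},\frac1{mt^2(1+mt^4)}\Bigr)dt\lesssim\frac{\log m}m.
\]
The region $t\simeq m^{-1/4}$, $s\lesssim m^{-1/2}$ gives $I_p\gtrsim m^{-p/8-3/4}$. The region $t\simeq m^{-3/8}$, $s\lesssim m^{-1/4}$ gives $I_{p'}\gtrsim m^{-3p'/16-5/8}$. Hence
\begin{equation}\label{eq:blow}
\mathcal R(I)\gtrsim m^{\frac1{16}-\frac1{8p}}/\log m\longrightarrow\infty.
\end{equation}

\emph{The domain $\Omega_3$.} Take $e=z_2z_3^m$, $s=|z_1|^2$ and $t=|z_2|^2$. Then \eqref{eq:blow} applies to \eqref{eq:mono}, with $W_q=(1-\psi_0)_+^{qm/2+\kappa}$.

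\emph{The domain $\Omega_4$.} Take $e=z_2z_3^{\mu-1}z_4^m$. Dilate $z'$ by $m^{-1/8}$ in \eqref{eq:mono} and let $m\to\infty$, with $\mu$ fixed. The powers of $m$ cancel in $\mathcal R$. By dominated convergence, a bound on $L^p$ would bound $\mathcal R(J)$ independently of $\mu$, where
\[
J_q=\iiint t^{q/2}r^{q(\mu-1)/2}e^{-\frac q2(s^4+t^4+r^4+st^2r)}\,ds\,dt\,dr.
\]
Replace $(s,t)$ by $(rs,rt)$ and integrate in $r$. With $N_q=q\mu/8+3/4$, this gives
\[
J_q=\tfrac14\Gamma(N_q)(q/2)^{-N_q}\iint t^{q/2}(1+\psi_0)^{-N_q}\,ds\,dt.
\]
By Stirling's formula, the factor before the integral is comparable to $\mu^{1/4}(\mu/4e)^{q\mu/8}$, so it cancels in $\mathcal R$. Now \eqref{eq:blow}, with $\mu$ in place of $m$, shows that $\mathcal R(J)\to\infty$.
\end{proof}

\subsection{Additional remarks}

By Theorem \ref{thm:proj}, neither $\Omega_3$ nor $\Omega_4$ is saturated at all its boundary points. The domain $\Omega_4$ contradicts the $L^p$ regularity stated for $h$-extendible domains in \cite{KR}.

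We do not know whether saturation is necessary for the $L^p$ estimates. Nor do we know whether Theorems \ref{thm:kernel} and \ref{thm:proj} remain true when cells are allowed to be arbitrary holomorphic embeddings of the ball.

\end{document}
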